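# Sharp asymptotics and a method of images for spread-out percolation above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider sufficiently spread-out Bernoulli percolation in dimensions $d>6$, at and slightly below criticality. We determine the full-space and half-space two-point functions up to constants, for all pairs of points and uniformly in the range. In particular, we obtain the exact exponential rate and the polynomial prefactors beyond the correlation length. We also prove asymptotic formulas with power-law relative error. In the half-space the formula is a method of images, with heights replaced by effective heights. It is new even at the critical point.

## 1. Introduction

Fix $d>6$. Each pair $u,v\in\mathbb Z^d$ with $1\le\|u-v\|_\infty\le L$ is open independently with probability $1-e^{-\beta c_L}$, where $c_L=((2L+1)^d-1)^{-1}$. Let $\beta_c$ be the critical point and $H=\{x\in\mathbb Z^d:x_1\ge0\}$. Put
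$$\tau(x-y)=\mathbb P_\beta[x\leftrightarrow y],\qquad \tau_H(x,y)=\mathbb P_\beta[x\leftrightarrow y\text{ in }H].$$
We write $|x|$ for the Euclidean norm, $\theta=L^{-d}$, and $\langle x\rangle=1+|x|/L$ (also for real numbers $x$). Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d$ unless stated otherwise.

### Previous results

Duminil-Copin and Panis [DP, Theorem 1.1] proved, for large $L$, $\beta\le\beta_c$ and $x\ne0$, that
$$\tau(x)\lesssim\theta\langle x\rangle^{2-d}e^{-\|x\|_\infty/L_\beta},\qquad \tau_H(0,x)\lesssim\theta\langle x_1\rangle^{1-d}e^{-x_1/L_\beta},$$
provided the sharp length $L_\beta$ is at least $L$. Their matching lower bounds hold for $\|x\|_\infty\le cL_\beta$, and in the half-space only when $x_1=\|x\|_\infty$. The other results known to us are as follows.

* **Full space, critical.** Exact asymptotics are due to Hara, van der Hofstad and Slade [HHS].
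* **Full space, subcritical.** Ornstein–Zernike asymptotics at fixed $\beta<\beta_c$ are due to Campanino and Ioffe [CI]. Near-critical upper bounds appear in [CHS, HMS]; see also [DMPS]. Panis and Schapira [PS2] proved a lower bound, with a different constant in the exponent. Blanc-Renaudie [B] proved a near-critical formula with additive error $o(|x|^{2-d-c})$, which is informative up to a logarithmic multiple of the correlation length. Liu and Slade [LS] proved a general theorem on the crossover from critical to Ornstein–Zernike decay. For percolation they verified its hypotheses for the nearest-neighbour model in $d\ge15$.
* **Half-space.** Following [CH, CHS], Panis and Schapira [PS1] determined the critical $\tau_H(x,y)$ up to constants for all $x,y$, assuming only $d>6$ and $\tau(x)\asymp|x|^{2-d}$.

### Main theorem

For $\beta<\beta_c$ define
$$\chi=\sum_x\tau(x),\qquad \kappa^{-2}=\frac1{2d\chi}\sum_x|x|^2\tau(x),\qquad b=\frac1{\chi\kappa^2},\qquad \varphi(x)=-\lim_{n\to\infty}\frac{\log\tau(nx)}n .$$
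At $\beta_c$ we set $\kappa=0$ and $\varphi=0$, and $b$ is a constant provided by the theorem. Let $Y_\kappa(|x|)$ be the Green function of $\kappa^2-\Delta$ on $\mathbb R^d$:
$$Y_\kappa(r)=\int_0^\infty(4\pi t)^{-d/2}e^{-\kappa^2t-r^2/4t}\,dt .$$
Finally, put
$$\Theta(r,v)=1-\frac{Y_\kappa(\sqrt{r^2+4v})}{Y_\kappa(r)},\qquad \varepsilon=\kappa L,\qquad\lambda(x)=\varepsilon+\langle x\rangle^{-1}.$$

**Theorem 1.** *There are $L_0,\gamma>0$, depending only on $d$, such that the following holds for $L\ge L_0$ and $\beta_c-\gamma\le\beta\le\beta_c$. We have $b\asymp L^2$, $\varepsilon\lesssim(\beta_c-\beta)^{1/2}$ and $\varphi(x)=\kappa|x|(1+O(\varepsilon^{1/2}))$. Moreover:*

**(a)** *For all $z\ne0$ and all distinct $x,y\in H$,*
$$\tau(z)\asymp\theta\,\frac{(1+\kappa|z|)^{(d-3)/2}}{\langle z\rangle^{d-2}}\,e^{-\varphi(z)},\qquad
\frac{\tau_H(x,y)}{\tau(x-y)}\asymp1\wedge\frac{\langle x_1\rangle\langle y_1\rangle(1+\kappa|x-y|)}{\langle x-y\rangle^2}.$$

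**(b)** *For $|z|\ge L$,*
$$\tau(z)=\bigl(1+O(\lambda(z)^{1/48})\bigr)\,b^{-1}Y_\kappa(|z|)\,e^{\kappa|z|-\varphi(z)} .$$

**(c)** *There is a function $h=h_{\beta,L}$ on $\{0,1,\dots\}$, with $h(k)\asymp k+L$ and $h(k)=k+O(L\langle k\rangle^{11/12})$, such that for all distinct $x,y\in H$,*
$$\tau_H(x,y)=\bigl(1+O(\lambda(x-y)^{1/48})\bigr)\,\tau(x-y)\,\Theta\bigl(|x-y|,\,h(x_1)h(y_1)\bigr).$$

**Corollary 2.** *At $\beta_c$, with $A=Y_0(1)/b$, uniformly over $x,y\in H$ as $|x-y|/L\to\infty$,*
$$\tau_H(x,y)\sim\frac A{|x-y|^{d-2}}-\frac A{\bigl(|x-y|^2+4h(x_1)h(y_1)\bigr)^{(d-2)/2}} .$$
*In particular, $\tau_H(0,x)\sim2(d-2)A\,h(0)h(x_1)|x|^{-d}$.*

**What is new.** To our knowledge, (c) is the first asymptotic formula for the high-dimensional $\tau_H$ at or near criticality, and (a) is the first sharp estimate for it that holds uniformly near $\beta_c$ at all distances. For example, the half-space bound of [DP] becomes
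$$\tau_H(0,x)\asymp\theta\,\langle x_1\rangle\langle x\rangle^{-d}(1+\kappa|x|)^{(d-1)/2}e^{-\varphi(x)}\qquad(x\in H\setminus\{0\}).$$
The full-space statements establish the crossover for the spread-out model in every dimension $d>6$.

At fixed $\beta<\beta_c$, the relative errors in (b) and (c) are small with $\beta_c-\beta$, but we do not claim that they vanish at infinite distance. We do not treat $\beta<\beta_c-\gamma$.

**Method.** We use the lace expansion to invert the matrices $\tau$ and $\tau_H$. The key estimate, (3.2), says that the two inverses differ by a potential decaying faster than the inverse square of the distance to the wall. In the full space we build an explicit approximate solution and correct it in a Banach algebra. The use of such an algebra follows [BHK], and the use of the Wulff shape follows [CI, LS]. In the half-space we compare $\tau_H$ with the odd reflection of $\tau$, using a "3G inequality" as in potential theory [CFZ].

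## 2. Conventions and cited results

Until Section 6 we assume $\beta_c-\gamma\le\beta<\beta_c$, so that $\tau$ decays exponentially. We increase $L_0$ and decrease $\gamma$ finitely many times.

A function $f$ is identified with the matrix $f(x,y)=f(x-y)$. Inequalities between matrices are entrywise. The identity is $I$ or $\delta$, and $P(u,v)$ is the probability that $uv$ is open. We extend $\tau_H$ by zero.

**Percolation inputs.** We use the BK inequality and the bound $\chi\ge(\beta_c-\beta)^{-1}$ of [AN]. From [DP, Proposition 3.9 and Lemma 2.4] we use $1\le\beta_c\le1+O(\theta)$ and the following bounds, valid for $L\ge L_0$ and $\beta<\beta_c$:
$$\tau(x)\lesssim\theta\langle x\rangle^{2-d}\quad(x\ne0),\qquad \tau_H(x,u)\lesssim\theta\langle x_1\rangle^{1-d}\quad(u_1\le L,\ u\ne x),\tag{2.1}$$
$$\sum_{u\in H,\,z\notin H}\tau_H(x,u)P(u,z)\lesssim1,\qquad\sum_{u:\,u_1=k}\tau_H(x,u)\lesssim\mathbf 1_{k=x_1}+\frac{\langle k\rangle}L.\tag{2.2}$$
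The one further input, the basic lace expansion identity, is stated as (3.5).

**Convolutions.** Put $\omega_{s,a}(x)=\theta\langle x\rangle^{-s}e^{-a|x|}$, $g_*=\omega_{d-2,a}$ and $g=\delta+g_*$, where $0\le a\le2/L$. We use the following elementary bounds freely (cf. [HHS, Proposition 1.7]):
$$(\delta+\omega_{s,a})*(\delta+\omega_{s',a})\lesssim\delta+\omega_{s',a}\qquad(\text{fixed }s>d,\ 0<s'\le s),$$
$$P*g\lesssim g_*,\qquad g*g\lesssim\delta+\omega_{d-4,a},\qquad g*g*g\lesssim\delta+\theta,\qquad g_**g*g\lesssim\theta .$$

**Bessel functions.** Write $Y=Y_1$, so that $Y_\kappa(r)=\kappa^{d-2}Y(\kappa r)$. It is standard that $Y''+(d-1)Y'/r=Y$, that $\int Y(|x|)\,dx=1$, and that
$$Y\asymp r^{2-d}(1+r)^{\frac{d-3}2}e^{-r},\quad -\frac{Y'}Y\asymp1+\frac1r,\quad|Y^{(j)}|\lesssim\Bigl(1+\frac1r\Bigr)^jY,\quad\Bigl|\Bigl(\frac{Y'}Y\Bigr)'\Bigr|\lesssim\frac1{r^2}.\tag{2.3}$$
Also $Y'/Y=-1-\frac{d-1}{2r}+O(r^{-2})$ for $r\ge1/4$.

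Let $\psi(r)=-2Y_\kappa'(r)/(rY_\kappa(r))$. Then $\psi\asymp(1+\kappa r)/r^2$, $|\psi'|\lesssim\psi/r$, and
$$-\log(1-\Theta(r,v))=\int_0^v\psi(\sqrt{r^2+4u})\,du.$$
Treating the cases $v\psi(r)\le1$ and $v\psi(r)>1$ separately gives
$$\Theta\asymp1\wedge v\psi(r),\qquad|\partial_r\log\Theta|\lesssim1/r,\qquad|\partial_v\log(\Theta/v)|\lesssim\psi(r)\wedge v^{-1}.\tag{2.4}$$
Consequently $\Xi(r,t,t')=\Theta(r,tt')/(tt')$ satisfies, for $t,t'>0$ with $t'\lesssim r+t$,
$$|\partial_r\log\Xi|\lesssim1/r,\qquad|\partial_t\log\Xi|\lesssim t^{-1}\wedge(\kappa+r^{-1}).\tag{2.5}$$

## 3. The inverse of the two-point function

Put $\sigma=1/12$ and
$$J=\delta+\omega_{2d-4,2a},\qquad\mathcal V(x,y)=(\langle x_1\rangle\vee\langle y_1\rangle)^{-2-\sigma}(\delta+\omega_{d+\sigma,2a})(x-y).$$

**Proposition 3.1.** *Suppose that $\tau\le\delta+K\omega_{d-2,a}$ with $0\le a\le1/L$, and that $L$ is large in terms of $K$. Then $\tau$ and $\tau_H$ have symmetric inverses $F$ and $F_H$, on $\mathbb Z^d$ and $H$ respectively. With constants depending on $K$,*
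$$|F-I+P|\lesssim\theta J,\qquad |F_H-I+P|\lesssim\theta J,\tag{3.1}$$
$$|F_H-F|\lesssim\theta\,\mathcal V\quad\text{on }H\times H.\tag{3.2}$$

*Proof.* **Step 1: removing a triangle.** For $f_i\in\{g,g_*\}$, let $f_{ij}=g$ if $f_i=f_j=g$, and $f_{ij}=g_*$ otherwise. A superscript $0$ means that $a$ is set to $0$. One of $|u-s|$ and $|s-y|$ is at least $|u-y|/2$, so
$$f_1(u,s)f_2(s,y)\lesssim f_{12}(u,y)\,[f_1^0(u,s)+f_2^0(s,y)].\tag{3.3}$$
Applying this twice and using the bounds on triple convolutions gives
$$\sum_{s,t}f_1(u,s)f_2(s,y)\,g(s,t)\,f_3(v,t)f_4(t,y)\lesssim f_{12}(u,y)f_{34}(v,y).\tag{3.4}$$
If $(f_1,f_2,f_3,f_4)=(g_*,g,g,g_*)$, the triple convolutions total $O(\theta+\delta(v,y))$. In that case the right side of (3.4) improves to $\theta\,g_*(u,y)g(v,y)$.

**Step 2: the expansion.** Consider percolation on $S\in\{\mathbb Z^d,H\}$, with two-point function $\tau_S$, and let $A\subset S$. Say that $v\leftrightarrow y$ *through* $A$ if $v\leftrightarrow y$ and every open path between them meets $A$, endpoints included. Call the probability of this event $\tau^A(v,y)$.

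Let $E(v,u;A)$ be the event that $v\leftrightarrow u$ through $A$, and that no directed pivotal edge for this connection has its tail connected to $v$ through $A$. Let $\mathcal C$ be the cluster of $v$ when the edge $uu'$ is closed. The Hara–Slade identity ([HS]; see [BCHSS, Section 3] for general graphs) is
$$\tau^A(v,y)=\mathbb P[E(v,y;A)]+\sum_{u,u'\in S}P(u,u')\,\mathbb E\bigl[\mathbf 1_{E(v,u;A)}\bigl(\tau_S(u',y)-\tau^{\mathcal C}(u',y)\bigr)\bigr].\tag{3.5}$$
Define
$$\pi_0^A(v,y)=\mathbb P[E(v,y;A)],\qquad\pi^A_{n+1}(v,y)=\sum_{u,u'}P(u,u')\,\mathbb E[\mathbf 1_{E(v,u;A)}\pi_n^{\mathcal C}(u',y)].$$
Iterating (3.5) gives
$$\tau^A=\Pi^A(I+P\tau_S),\qquad\Pi^A=\sum_{n\ge0}(-1)^n\pi_n^A.\tag{3.6}$$
The remainder at stage $n$ is at most $\pi_n^AP\tau_S$. Step 3 shows that it tends to $0$ and that the series converges.

**Step 3: diagrams.** Let $\alpha(v,t)\lesssim g(v,t)$ be the probability of an open path from $v$ to $t$ that avoids $A$ except possibly at $t$.

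On $E(v,u;A)$, let $t$ be the head of the last pivotal edge, or $t=v$ if there is none. There are three edge-disjoint open paths. One goes from $v$ to $t$ and avoids $A$ except possibly at $t$. The other two go from $t$ to $u$, and each meets $A$. If $z'\in\mathcal C$, a further disjoint path joins $z'$ to a vertex $s$ of one of these three. We then take a $t$–$u$ path other than that one and mark its first vertex $z\in A$. By BK,
$$\pi_0^A(v,u)\lesssim\sum_{t,\ z\in A}\alpha(v,t)\alpha(t,z)g(z,u)g(t,u),\tag{3.7}$$
$$\mathbb P[E(v,u;A),\,z'\in\mathcal C]\lesssim\sum_{s,t,\ z\in A}\alpha(t,z)g(z,u)g(s,z')\bigl[\alpha(v,t)g(t,s)g(s,u)+\alpha(v,s)\alpha(s,t)g(t,u)\bigr].$$

We claim that, for all $A$,
$$\pi_n^A(v,y)\le C_n\sum_{t,\ z\in A}g(v,t)g(t,y)g(t,z)g_n(z,y),\tag{3.8}$$
where $g_0=g$ and $C_0,C_1\lesssim1$, while $g_n=g_*$ and $C_{n+1}\lesssim\theta C_n$ for $n\ge1$.

The case $n=0$ is (3.7). Insert (3.8) into the definition of $\pi_{n+1}^A$. By Step 1,
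$$C_n\sum_{t',z'}g_*(u,t')g(t',y)g(t',z')g(s,z')g_n(z',y)\lesssim C_n'\,g_*(u,y)g(s,y),$$
where $C_0'=C_0$ and $C_n'=\theta C_n$ for $n\ge1$. In the first term of the square bracket, sum over $s,u$ using (3.4). This yields
$$\begin{aligned}\pi^A_{n+1}(v,y)\lesssim{}& C_n'\sum_{t,\ z\in A}\alpha(v,t)g(t,y)\alpha(t,z)g_*(z,y)\\&+C_n'\sum_s\alpha(v,s)g(s,y)\sum_{t,u,\ z\in A}\alpha(s,t)\alpha(t,z)g(t,u)g(z,u)g_*(u,y).\end{aligned}\tag{3.9}$$
In the second line, the sum over $t,u$ is $O(g(s,z)g_*(z,y))$ by (3.4). This proves (3.8).

Sum (3.8) over all $z$. The pointwise product $g\cdot(g*g)$ is $O(\delta+\omega_{2d-6,a})$, and $2d-6>d$. Hence $\pi_n^A\lesssim C_ng$, and
$$|\Pi^A|\lesssim g.\tag{3.10}$$

**Step 4: proof of (3.1).** Take $A=S$ and write $\Pi_S=\Pi^S$. Then $\tau^A=\tau_S$, $\alpha=\delta$ and $\pi_0^A(v,v)=1$. So (3.7) and (3.9) give $|\Pi_S-I|\lesssim g\cdot g_*\lesssim\theta J$. A Neumann series gives $|\Pi_S^{-1}-I|\lesssim\theta J$.

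By (3.6), $F_S=\Pi_S^{-1}-P$ is a left inverse of the bounded symmetric operator $\tau_S$. It is therefore a symmetric two-sided inverse.

**Step 5: proof of (3.2).** Take $S=\mathbb Z^d$ and $A=H^c$, and write $\Pi=\Pi_{\mathbb Z^d}$. Then (3.6) reads $\tau-\tau_H=\Pi^A\Pi^{-1}\tau$. Multiplying by $F$ on the right and by $F_H$ on the left gives
$$F_H-F=F_H\,\Pi^A\,\Pi^{-1}\quad\text{on }H\times H.\tag{3.11}$$

We claim that, for $y\in H$,
$$|\Pi^A(v,y)|\lesssim\theta\langle y_1\rangle^{2-d}e^{-ay_1}\,(g*g)(v,y).\tag{3.12}$$
For $z\in A$ we have $g(z,y)\le\theta\langle y_1\rangle^{2-d}e^{-ay_1}$, and $\sum_{z\in A}\alpha(t,z)\lesssim1$ by (2.2). This handles (3.7) and the first line of (3.9). In the second line, apply (3.3) to $g(z,u)g_*(u,y)$. It remains to check that
$$\sum_{t,u,\ z\in A}\alpha(s,t)\alpha(t,z)g(t,u)\,[g^0(z,u)+g^0(u,y)]\lesssim1.$$
The term with $g^0(u,y)$ is bounded by a triple convolution. In the other term, the vertices $t\in A$ contribute $O(1)$. The vertices $t\in H$ contribute $O(\sum_t\tau_H(s,t)\langle t_1\rangle^{4-d})$, which is $O(1)$ by (2.2) and $d>6$. This proves (3.12).

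Next we show that
$$|F_H-F|(x,y)\lesssim\theta\langle y_1\rangle^{2-d}(\delta+\omega_{d-4,2a})(x-y).\tag{3.13}$$
For $|x-y|>y_1/4$ this follows from (3.1). Otherwise use (3.11), with last factor $\Pi^{-1}(y',y)$. The terms with $|y'-y|\le y_1/2$ are handled by (3.12), since $e^{-ay_1/2}\le e^{-2a|x-y|}$. For the remaining $y'$, (3.10) gives $|F_H\Pi^A|(x,y')\lesssim\theta\langle y_1\rangle^{2-d}$, and the sum of $|\Pi^{-1}(y',y)|$ over these $y'$ is $O(\theta\langle y_1\rangle^{4-d}e^{-ay_1})$. This proves (3.13).

By symmetry we may replace $y_1$ by $x_1\vee y_1$ in (3.13). Take the geometric mean of (3.13) and of $|F_H-F|\lesssim\theta J$, with weights $5/12$ and $7/12$. For $d\ge7$,
$$\tfrac5{12}(d-2)\ge2+\sigma,\qquad\tfrac5{12}(d-4)+\tfrac7{12}(2d-4)\ge d+\sigma,$$
and (3.2) follows. ∎

By (2.1), the proposition applies with $a=0$. The inverse $F$ is translation invariant and has the lattice symmetries. Taking moments in $F*\tau=\delta$ gives
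$$\sum_xF(x)=\chi^{-1}=b\kappa^2,\qquad\sum_x|x|^2F(x)=-2db.$$
Thus $b\asymp L^2$ by (3.1), and $\varepsilon^2\asymp\chi^{-1}\le\beta_c-\beta\le\gamma$.

Let $\Phi(\mu)=\sum_xF(x)e^{\mu\cdot x}$. We have $|\cosh z-1-z^2/2|\lesssim|z|^{5/2}e^{|z|}$ and $2d-4-\frac52>d$. So under the hypothesis of Proposition 3.1,
$$\Phi(\mu)=b(\kappa^2-\mu\cdot\mu)+O((L|\mu|)^{5/2})\qquad(\mu\in\mathbb C^d,\ |\mu|\le2a).\tag{3.14}$$

**Proposition 3.2 (mass gap).** *The hypothesis of Proposition 3.1 holds with $a=4\kappa/5$ and some $K=K(d)$.*

*Proof.* By (2.1) and exponential decay, it holds with a constant $K_1(d)$ and some $a>0$, which may depend on $\beta$ and $L$.

Suppose that it holds with $K$ and some $a\in(0,4\kappa/5]$. Put $\nu=2a\wedge\frac9{10}\kappa$. If $\gamma$ is small in terms of $K$, then (3.14) gives $\Phi(\mu)\ge1/(10\chi)$ for real $|\mu|\le\nu$.

For a unit vector $e$, the sum $\sum_x\tau(x)e^{te\cdot x}$ is a power series in $t$ with nonnegative coefficients, equal to $1/\Phi(te)$ near $0$. By Pringsheim's theorem and monotone convergence,
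$$\sum_x\tau(x)e^{\nu e\cdot x}\le10\chi.\tag{3.15}$$

The constants in the rest of the proof do not depend on $K$. Let $R=\lceil1/\nu\rceil\ge L$ and $\|x\|_\infty>2R$. For $R<r\le2R$, split a path from $0$ to $x$ at its first exit from $[-r,r]^d$. By BK and (2.1),
$$\tau(x)\lesssim\theta(L/R)^{d-1}\sum_{r<\|z\|_\infty\le r+L}\tau(x-z).$$
Average over $r$ and use (3.15) with $e=x/|x|$:
$$\tau(x)\lesssim R^{-d}\sum_{\|z\|_\infty\le3R}\tau(x-z)\lesssim\nu^d\chi e^{-\nu|x|}\lesssim L^{-2}\nu^{d-2}e^{-\nu|x|}\lesssim\omega_{d-2,\,8\nu/9}(x).$$
For $0<\|x\|_\infty\le2R$ the last bound follows from (2.1).

So the hypothesis holds with a constant $K_2(d)$ and with $a$ replaced by $\frac{16}9a\wedge\frac45\kappa$. Take $K=K_1\vee K_2$ and repeat finitely many times. ∎

From now on $2a=1.6\,\kappa$ and $\eta=\varepsilon^{1/2}$.

## 4. The full space

### 4.1 The norm and the weights

By (3.14) and Cauchy's estimates, $\chi\Phi(\kappa\nu)-(1-|\nu|^2)$ and its derivatives of any fixed order are $O(\eta)$ on the real ball $|\nu|\le3/2$. Hence $\{|\mu|\le3\kappa/2:\Phi(\mu)\ge0\}$ is a convex body.

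For now, let $\varphi$ denote its support function. We check in §4.4 that this agrees with the definition in Section 1. The function $\varphi$ is a norm, even in each coordinate. By the implicit function theorem, $\varphi(x)/\kappa-|x|$ and its derivatives of any fixed order are $O(\eta)$ on the unit sphere. Since $\partial_1\varphi$ is odd in $x_1$, it follows that
$$\partial_1\varphi(x)=(1+O(\eta))\,\kappa x_1/|x|.\tag{4.1}$$
Moreover, $\mu=\nabla\varphi(x)$ satisfies
$$\Phi(\mu)=0,\qquad\nabla\Phi(\mu)=-\varsigma(x)\,x,\tag{4.2}$$
where $\varsigma$ is homogeneous of degree $-1$ and $|\varsigma(x)|\lesssim L^2\kappa/|x|$.

Both $\varphi$ and $\varphi-\frac\kappa2|\cdot|$ are convex. Their tangent planes at $x\neq0$ give, with $e=x/|x|$,
$$\mathfrak d:=\varphi(y)+\varphi(x-y)-\varphi(x)\ \ge\ \varphi(y)-\mu\cdot y\ \ge\ \tfrac\kappa2(|y|-e\cdot y).\tag{4.3}$$

Set $\rho=1/10$ and
$$\ell(x)=\frac{\langle x\rangle}{\sqrt{1+\kappa|x|}},\quad m(x)=\theta\frac{(1+\kappa|x|)^{\frac{d-1}2}}{\langle x\rangle^d},\quad M=me^{-\varphi},\quad G=\ell^2M,\quad W(x)=\langle x\rangle^{-\rho}M(x).$$
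Thus $G$ is the function in the first estimate of Theorem 1(a). The functions $m$ and $m\ell^2$ decrease with $|x|$, and $\ell^2/\langle x\rangle$ increases. All three change by bounded factors when $|x|$ doubles. Also $\ell^2\asymp\langle x\rangle/\lambda$, $\ell^2\ge\langle x\rangle$ and $1/\ell\lesssim\lambda$.

For a unit vector $e$ put $M_e(y)=m(y)\exp(-\frac\kappa4(|y|-e\cdot y))$. Then $M\le M_e$. With $e=x/|x|$, (4.3) gives
$$M(y)e^{-\varphi(x-y)}\le M_e(y)\,e^{-\mathfrak d/2}e^{-\varphi(x)}.\tag{4.4}$$
The exponential in $M_e$ has spherical average $O((1+\kappa|y|)^{-(d-1)/2})$. Therefore
$$\sum_{r\le\langle y\rangle\le2r}M_e(y)\lesssim1\qquad(r\ge1).\tag{4.5}$$

Restricting by symmetry to $|y|\le|x-y|$, we obtain $W*W\lesssim W$ from (4.4) and (4.5). So the norm $\|u\|=\sup|u|/(\delta+W)$ satisfies $\|u*v\|\lesssim\|u\|\,\|v\|$.

### 4.2 An approximate solution

Fix a smooth $\zeta:[0,\infty)\to[0,1]$, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. For $x\in\mathbb R^d$ let
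$$B(x)=b^{-1}\kappa^{d-2}\,Y(\varphi(x))\,\zeta(|x|/L).$$
Then $B\asymp G$ for $|x|\ge L$.

Let $\mathcal D=x_1^{-1}\partial_1$. Since $\varphi$ is even in $x_1$, the function $\mathcal D^j\varphi$ is smooth away from $0$ and homogeneous of degree $1-2j$. The chain rule and (2.3) give, for fixed $i,j$,
$$|\nabla^i\mathcal D^jB|\lesssim(\lambda/L)^i(L\ell)^{-2j}G.\tag{4.6}$$

**Lemma 4.1.** *The function $f=F*B$ satisfies $|f(x)|\lesssim\langle x\rangle^{-1/5}M(x)$ and $\sum f=1+O(\eta)$.*

*Proof.* We have $\sum f=b\kappa^2\sum B$ and $\kappa^d\int Y(\varphi(x))\,dx=1+O(\eta)$. The cutoff and the passage from sum to integral cost $O(\varepsilon)$. This proves the second claim.

For $|x|\le2L$ we have $|f|\lesssim\theta$. So let $|x|>2L$ and put $s=1+\kappa|x|$. The kernel $F$ decays at rate $1.6\kappa$, while $\varphi(y)\le1.1\kappa|y|$. Hence
$$\sum_{|y|>|x|/2}|F(y)|B(x-y)\lesssim e^{-\varphi(x)}\theta^2\sum_{|y|>|x|/2}\langle y\rangle^{4-2d}\langle x-y\rangle^{2-d}\lesssim\frac{M(x)}{\langle x\rangle},$$
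where we used $2d-6\ge d+1$. We estimate the rest of the convolution in two ways.

*First estimate.* For $|y|\le|x|/2$, replace $B(x-y)$ by its second-order Taylor polynomial at $x$. By (4.6), the error is $O((\lambda|y|/L)^{5/2}e^{1.1\kappa|y|}G(x))$. For $|y|>|x|/2$ the polynomial itself obeys this bound. Therefore
$$f=b(\kappa^2-\Delta)B+O(\lambda^{5/2}G+M/\langle x\rangle).$$
We have $|\nabla\varphi|^2=\kappa^2(1+O(\eta))$ and $\Delta\varphi=(d-1)\kappa^2\varphi^{-1}(1+O(\eta))$. The differential equation for $Y$ then gives $b(\kappa^2-\Delta)B=O(\eta\lambda^2G)$. Since $\eta\le\lambda^{1/2}$,
$$|f|\lesssim s^{3/2}\langle x\rangle^{-1/2}M.\tag{4.7}$$
This suffices when $\kappa|x|\le1$.

*Second estimate, for $\kappa|x|\ge1$.* Write $B=e^{-\varphi+\alpha}$. The expansion of $Y'/Y$ gives
$$|\nabla\alpha|\lesssim|x|^{-1},\qquad|\nabla^2\alpha|\lesssim|x|^{-2},\qquad x\cdot\nabla\alpha=-\tfrac{d-1}2+O(1/s).$$
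Let $\mu=\nabla\varphi(x)$. For $|y|\le|x|/2$, convexity of $\varphi$ shows that $e^{-\mu\cdot y}B(x-y)/B(x)$ is bounded above. Expanding its logarithm gives
$$e^{-\mu\cdot y}\frac{B(x-y)}{B(x)}=1-y\cdot\nabla\alpha-\tfrac12\,y\cdot\nabla^2\varphi\,y+O\Bigl(\frac{|y|^2(1+\kappa|y|)^2}{|x|^2}\Bigr).$$
For $|y|>|x|/2$, the polynomial on the right is itself of the order of the error term. Summing against $F(y)e^{\mu\cdot y}$ gives
$$f=B\Bigl[\Phi(\mu)-\nabla\Phi(\mu)\cdot\nabla\alpha-\tfrac12\operatorname{tr}\bigl(\nabla^2\Phi(\mu)\nabla^2\varphi\bigr)+O(\langle x\rangle^{-2})\Bigr]+O(M/\langle x\rangle).$$
Taking the divergence in $x$ of the second identity in (4.2) shows that the trace equals $-(d-1)\varsigma$. The first three terms in the bracket therefore total $\varsigma\,(x\cdot\nabla\alpha+\frac{d-1}2)=O(\langle x\rangle^{-2})$. Hence $|f|\lesssim M/s$.

The geometric mean of this bound and (4.7), with weights $3/5$ and $2/5$, proves the lemma. ∎

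**Lemma 4.2.** *We have $\tau=Q_0+B*Q_1$, where $Q_0,Q_1$ are even in each coordinate, $\|Q_i\|\lesssim1$, and $\sum Q_1=1+O(\eta)$.*

*Proof.* Let $D$ be the uniform law on $[-L,L]^d\cap\mathbb Z^d$. By (3.1) and $\sum F=O(\varepsilon^2)$, we have $\|F-\delta+D\|\lesssim\theta+\varepsilon^2$.

Let $N\ge3$ and $R=L\sqrt N$, and assume $\varepsilon N\le1$. The law $D$ is a product measure. Its one-dimensional Fourier transform at $k+it$ is bounded by $e^{CL^2t^2}(1+cL^2k^2)^{-1/2}$ for $|k|\le\pi$ and $|t|\le1/L$. Fourier inversion with $t=\pm1/R$ gives the standard bounds
$$D^{*N}(x)+R\,|D^{*N}(x\pm e_i)-D^{*N}(x)|\lesssim R^{-d}e^{-|x|/R},$$
where $e_i$ is a coordinate vector.

Put $\tilde f=\delta-f$. Lemma 4.1 and (4.5) give $\sum\tilde f=O(\eta)$ and $\sum|\tilde f(y)|\langle y\rangle^{1/6}\lesssim1$. Write
$$D^{*N}*\tilde f(x)=D^{*N}(x)\sum_y\tilde f(y)+\sum_y\tilde f(y)\bigl[D^{*N}(x-y)-D^{*N}(x)\bigr].$$
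Let $\mathcal E(x)=(1+\kappa|x|)^{(d-1)/2}e^{-\varphi(x)}$, which changes by bounded factors over distances $O(NL)$. We split the last sum.

* For $|y|\le R\vee\frac{|x|}2$, the bracket is $O((|y|/R)^{1/6}R^{-d}e^{-|x|/2R})$. It vanishes unless $|x|\lesssim NL$, where $\mathcal E(x)\asymp1$.
* The other $y$ carry total $|\tilde f|$-mass $O(N^{-1/12})$. Those with $D^{*N}(x-y)\ne0$ satisfy $|\tilde f(y)|\lesssim N^{-1/12}R^{-d}(1+|x|/R)^{-d-1/6}\mathcal E(x)$.

Consequently
$$|D^{*N}*\tilde f(x)|\lesssim(\eta+N^{-1/12})R^{-d}(1+|x|/R)^{-d-\rho}\mathcal E(x)\le(\eta+N^{-1/12})N^{1/20}W(x).$$

Let $B'=\sum_{0\le n<N}D^{*n}+D^{*N}*B$. Then
$$\|F*B'-\delta\|\le C(\eta+N^{-1/12})N^{1/20}+C_N(\theta+\varepsilon^2).$$
Choose $N$ large, and then $L_0$ large and $\gamma$ small. A Neumann series gives a convolution inverse $Q$ of $F*B'$ with $\|Q\|\lesssim1$. Thus $\tau=B'*Q$, which has the stated form with $Q_1=D^{*N}*Q$. Summing $F*\tau=\delta$ gives $1=\chi^{-1}\sum Q_0+\sum f\sum Q_1$, which proves the last claim. ∎

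### 4.3 Asymptotics and reflected differences

**Proposition 4.3.** *For $|z|\ge L$ we have $\tau(z)=(1+O(\lambda(z)^{1/20}))B(z)$. Suppose that $|z|\ge2L$, and that $z'$ differs from $z$ only in the first coordinate, with $(z_1')^2-z_1^2=4v\ge0$. Then*
$$\tau(z)-\tau(z')=\bigl(1+O(\lambda(z)^{1/20})\bigr)B(z)\,\Theta(|z|,v)+O(W(z)).\tag{4.8}$$

*Proof.* For $x\in\mathbb R^d$ put
$$\tilde B(x)=\sum_yQ_1(y)B(x-y),\qquad\vartheta(x)=1+\frac{|x_1|}{L\ell(x)},\qquad G_j=\Bigl(\frac{\vartheta}{L\ell}\Bigr)^jG.$$
We have $\partial_1B=x_1\mathcal DB$ and $\partial_1^2B=\mathcal DB+x_1^2\mathcal D^2B$. So (4.6) gives $|\partial_1^jB|\lesssim G_j$ and $|\nabla\partial_1^jB|\lesssim(\lambda/L)G_j$ for $j\le2$. We claim that
$$|\partial_1^j\tilde B(x)-\partial_1^jB(x)|\lesssim\lambda(x)^{1/20}G_j(x)\qquad(|x|\ge L,\ j=0,1,2).\tag{4.9}$$

Write $w=x-y$ and $e=x/|x|$. Inequality (4.3) applied to $w$ says that $\mathfrak d\ge\kappa\bigl|w-|w|e\bigr|^2/(4|w|)$. Together with $\bigl|w-|w|e\bigr|\le2|w|$, this gives
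$$|w_1|\le|w|\,|x_1|/|x|+CL\ell(w)\sqrt{1+\mathfrak d}.$$
Also $|w|/(L\ell(w))\le\sqrt{1+\kappa|w|}$ and $\varphi(w)\le\varphi(x)+\mathfrak d$. Hence
$$\vartheta(w)\lesssim(1+\mathfrak d)\,\vartheta(x).\tag{4.10}$$

Split the sum defining $\partial_1^j\tilde B(x)$ into three parts, with $\lambda=\lambda(x)$.

* If $|y|\le L/(4\lambda)$, then $\partial_1^jB(w)=\partial_1^jB(x)+O((\lambda|y|/L)G_j(x))$. By (4.5) and Lemma 4.2, this part equals $\partial_1^jB(x)+O(\lambda^\rho G_j(x))$.
* If $|y|>L/(4\lambda)$ and $|w|\ge|x|/2$, then (4.4) and (4.10) give $W(y)G_j(w)\lesssim\langle y\rangle^{-\rho}M_e(y)G_j(x)$. This part is $O(\lambda^\rho G_j(x))$.
* If $|w|<|x|/2$, then likewise $W(y)G_j(w)\lesssim\langle x\rangle^{-\rho}M_e(w)G_j(x)$. This part is $O(\langle x\rangle^{-\rho}\log\langle x\rangle\,G_j(x))$.

This proves (4.9). The case $j=0$ gives the first assertion.

Let $|x|\ge2L$. By (2.3) and (4.1), $-\mathcal DB\asymp G/(L\ell)^2$. We deduce that
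$$\partial_1\tilde B(x)=(1+O(\lambda^{1/20}))\,\partial_1B(x).$$
Indeed, if $|x_1|\ge L\ell(x)/4$, this is (4.9) with $j=1$. Otherwise integrate the case $j=2$ from $(0,x_2,\dots,x_d)$, where both first derivatives vanish. Along that segment $\varphi$ changes by $O(\kappa x_1^2/|x|)=O(1)$, so $G_2\lesssim G(x)/(L\ell(x))^2$ there.

Integrating once more, from $|z_1|$ to $|z_1'|$, gives
$$\tilde B(z)-\tilde B(z')=(1+O(\lambda(z)^{1/20}))\,(B(z)-B(z')).$$
By (2.3) and (4.1), $\partial_1\log B(x)=(1+O(\eta))\,\partial_1\log Y_\kappa(|x|)$. Hence $1-B(z')/B(z)=(1+O(\eta))\Theta(|z|,v)$. The term $Q_0$ contributes $O(W(z))$. ∎

### 4.4 The full-space statements

**Lemma 4.4.** *For every $R$ there is $c_R>0$ such that, for $L$ large in terms of $R$, we have $\tau(x-y)\ge\tau_H(x,y)\ge c_R\theta$ whenever $x,y\in H$ and $|x-y|\le RL$.*

*Proof.* Let $P_H$ be the restriction of $P$ to $H$. From $F_H\tau_H=I$, (3.1) and $J*g\lesssim\delta+\theta$, we get $\tau_H\ge P_H\tau_H-C\theta^2$. Iterating, and using $\tau_H\ge I$, gives $\tau_H\ge P_H^n-C2^n\theta^2$.

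For a suitable $n=n(R)$ we have $P_H^n(x,y)\ge2c_R\theta$. To see this, confine the intermediate points to cubes in $H$ of side about $L/4$, placed along the segment from $x$ to $y$. ∎

Proposition 4.3, Lemma 4.4 and (2.1) give $\tau\asymp G$ away from $0$. This is the first half of Theorem 1(a), and it identifies $\varphi$ with the rate defined in Section 1. By (2.3), $\log(e^rY(r))$ has derivative $O(1/r)$. Since $\varphi=\kappa|x|(1+O(\eta))$, Theorem 1(b) follows.

## 5. The half-space

### 5.1 Reflection

Let $n_0\ge2$ be an integer. Put $t(z)=z_1+n_0L$ and $H'=\{z\in\mathbb Z^d:t(z)>0\}$. Let $\bar z$ be the reflection of $z$ in the plane $\{t=0\}$, and define
$$U(x,y)=\tau(x-y)-\tau(x-\bar y).$$
For $x,y\in H'$ with $|x-y|\ge2L$, formula (4.8) applies to $U(x,y)$ with $v=t(x)t(y)$. By (2.4), its main term is of order $M(\ell^2\wedge v/L^2)$.

It follows that $U(x,y)\ge0$ when $t(x),t(y)\ge L$ and $|x-y|\ge R_0L$, where $R_0$ does not depend on $n_0$. For $y\in H$, $x\in H'$ and $|x-y|\le R_0L$, Lemma 4.4 and (2.1) give $U(x,y)\ge\theta(c_{R_0}-Cn_0^{2-d})$. We can therefore fix $n_0=n_0(d)$ so that
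$$U(x,y)\ge0\qquad(x_1\ge-L,\ y\in H).\tag{5.1}$$
By (4.8) and (2.1), we also have $|U|\lesssim\Gamma$ on $H'\times H'$, where
$$\Gamma(x,y)=\delta(x,y)+M(x-y)\bigl(\ell(x-y)^2\wedge\langle x_1\rangle\langle y_1\rangle\bigr).$$
The second half of Theorem 1(a) is the statement $\tau_H\asymp\Gamma$.

Extend $F_H$ by zero. For $x\in H$ and $z\in H'$ put
$$V(x,z)=F_H(x,z)-F(x-z)+F(x-\bar z).$$
Since $F*\tau=\delta$ and $U(\bar z,y)=-U(z,y)$, we have on $H\times H'$
$$F_HU=I+VU,\qquad U=\tau_H+\tau_HVU.\tag{5.2}$$

Let $V_0(x,z)=P(x,z)\mathbf 1_{z\notin H}$. Then
$$0\le V_0\lesssim\mathcal V,\qquad|V-V_0|\lesssim\theta\,\mathcal V.\tag{5.3}$$
For $F_H-F$ on $H\times H$ this is (3.2). Each other term evaluates $F$ at a vector $u$ with $|u|\ge|x-z|$ and $\langle u\rangle\gtrsim\langle x_1\rangle\vee\langle z_1\rangle$. For these, use (3.1), $P(x,\bar z)=0$ and $2d-4\ge d+2+2\sigma$.

### 5.2 A 3G inequality

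In this subsection all vertices lie in $H'$. Let $\Gamma_e(x,w)\ge\Gamma(x,w)$ be defined like $\Gamma(x,w)$, with $M_e(w-x)$ in place of $M(x-w)$.

**Lemma 5.1.** *For every unit vector $e$ and every $R\ge1$,*
$$\sum_{w\ne x:\ w_1=k,\ \langle w-x\rangle\ge R}\Gamma_e(x,w)\lesssim\frac1L\,\frac{\langle x_1\rangle\langle k\rangle}{\langle x_1\rangle\vee\langle k\rangle\vee\sqrt R}.\tag{5.4}$$
*Consequently, for $0<u\le1$,*
$$\sum_{\langle w-x\rangle\ge R}\frac{\Gamma_e(x,w)}{\langle w_1\rangle^{1+\sigma}}\lesssim\frac{\langle x_1\rangle}{(\langle x_1\rangle\vee\sqrt R)^{\sigma}},\qquad\sum_w\Gamma_e(x,w)\frac{1\wedge u\langle w_1\rangle}{\langle w_1\rangle^{2+\sigma}}\lesssim u^\sigma.\tag{5.5}$$

*Proof.* Put $\nu=\kappa/4$ and $j=k-x_1$, and let $q$ be the first coordinate of $\nu e$. Let $s,s'>0$ with $s'-s=j$. The integral defining $Y_\nu$ gives
$$\int_{z_1=j}\Bigl[Y_\nu(|z|)-Y_\nu\bigl(\sqrt{|z|^2+4ss'}\bigr)\Bigr]e^{\nu e\cdot z}\,dz_2\cdots dz_d=e^{qj}\,\frac{e^{-|qj|}-e^{-|q|(s+s')}}{2|q|}\le s\wedge s'.$$
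For $q=0$ the bound follows from Fatou's lemma.

By (2.3) and (2.4), the integrand is at least $cL^2M_e(z)(\ell(z)^2\wedge ss'/L^2)$. This function changes by bounded factors over unit distances, so
$$\sum_{z:\,z_1=j}M_e(z)\bigl(\ell(z)^2\wedge ss'/L^2\bigr)\lesssim(s\wedge s')/L^2.$$
If $\sqrt R\le\langle x_1\rangle\vee\langle k\rangle$, the choice $s=t(x)+L$ proves (5.4). Otherwise take $s=t(x)+L\sqrt R$. Since $\ell(z)^2\ge\langle z\rangle$, the sum of $M_e(z)$ over $z_1=j$, $\langle z\rangle\ge R$ is $O(1/(L\sqrt R))$. This again gives (5.4). Summing over $k$ gives (5.5). ∎

**Lemma 5.2.** *We have*
$$\sum_{w,z}\Gamma(x,w)\mathcal V(w,z)\Gamma(z,y)\lesssim\Gamma(x,y),\tag{5.6}$$
$$\sum_{w,z}\Gamma(x,w)\mathcal V(w,z)\langle z_1\rangle\lesssim\langle x_1\rangle^{1-\sigma}.\tag{5.7}$$
*For $R\ge1$, these sums also satisfy the following tail bounds.*

1. *In (5.6), the terms with $|w-z|>RL$, or with $w$ farther than $RL$ from both $x$ and $y$, total $O((\varepsilon+1/R)^{\sigma/2}\Gamma(x,y))$.*
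2. *In (5.7), the terms with $|w-z|>RL$ or $|w-x|>RL$ total $O(R^{-\sigma/2}\langle x_1\rangle)$.*

*Proof.* We have $\sum_z\mathcal V(w,z)\langle w-z\rangle^{\sigma/2}\langle z_1\rangle\lesssim\langle w_1\rangle^{-1-\sigma}$. With (5.5), this proves (5.7) and its tail bound. The other assertions follow from
$$\sum_z\mathcal V(w,z)\langle w-z\rangle^{\sigma/2}\Gamma(z,y)\lesssim\langle w_1\rangle^{-2-\sigma}\Gamma(w,y),\tag{5.8}$$
$$\sum_{w:\ \langle w-x\rangle\wedge\langle w-y\rangle\ge R}\Gamma(x,w)\langle w_1\rangle^{-2-\sigma}\Gamma(w,y)\lesssim(\varepsilon+1/R)^{\sigma/2}\Gamma(x,y).\tag{5.9}$$
The cases $w=y$ of (5.8) and $x=y$ of (5.9) follow from $\Gamma\lesssim\delta+\omega_{d-2,0}$, so we exclude them.

*Proof of (5.8).* If $|z-y|\ge|w-y|/2$, then
$$\Gamma(z,y)\lesssim\Gamma(w,y)\,e^{\varphi(w-z)}\bigl(1\vee\langle z_1\rangle/\langle w_1\rangle\bigr).$$
The decay of $\mathcal V$ absorbs the last two factors, and these $z$ contribute as claimed.

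For the other $z$, use $\omega_{d+\sigma/2,2a}(w-z)\lesssim m(w-y)e^{-\varphi(w-z)}$ and (4.4), with $e$ the direction of $w-y$. Their contribution is at most a constant times
$$M(w-y)\sum_{|z-y|<|w-y|/2}(\langle w_1\rangle\vee\langle z_1\rangle)^{-2-\sigma}\,\Gamma_e(y,z).$$
This sum is $O(\langle w_1\rangle^{-2-\sigma}\ell(w-y)^2)$ by (4.5). It is also $O(\langle w_1\rangle^{-1-\sigma}\langle y_1\rangle)$ by (5.4). This proves (5.8).

*Proof of (5.9).* By symmetry, restrict to $|w-y|\ge|w-x|$. Let $e$ be the direction of $y-x$.

If $\langle x_1\rangle\langle y_1\rangle\le\ell(x-y)^2$, use $\Gamma(w,y)\le M(w-y)\langle w_1\rangle\langle y_1\rangle$ and (4.4). The summand is at most a constant times
$$\Gamma(x,y)\,\Gamma_e(x,w)\,\langle w_1\rangle^{-1-\sigma}/\langle x_1\rangle,$$
and the first bound in (5.5) applies.

Otherwise $\Gamma(x,y)=G(x-y)$. Since $\langle y_1\rangle\le\langle w_1\rangle+\langle w-y\rangle$, we have
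$$\Gamma(w,y)\lesssim G(w-y)\bigl(1\wedge\lambda(w-y)\langle w_1\rangle\bigr),\qquad\lambda(w-y)\le\varepsilon+1/R.$$
Now use (4.4) and the second bound in (5.5). ∎

### 5.3 The upper bound and the effective height

By (5.1), $\tau_HV_0U\ge0$ on $H\times H$. So (5.2) and (5.3) give
$$\tau_H\le C\Gamma+C\theta\,\tau_H\mathcal V\Gamma.$$
Iterate this $n$ times and use (5.6). The remainder is at most $(C'\theta)^n\tau_H\mathcal V\Gamma$, which tends to $0$ entrywise. Therefore
$$\tau_H\lesssim\Gamma.\tag{5.10}$$

Define $h=t-\tau_HVt$ on $H$. By translation invariance along the wall, $h(x)$ depends only on $x_1$. By (5.7) and (5.10),
$$|h(x)-t(x)|\lesssim L\langle x_1\rangle^{1-\sigma}.\tag{5.11}$$

We need a lower bound on $h$. The function $t$ is affine and odd under the reflection, and $F$ is even. Hence $F_Ht=t/\chi+Vt$, and so $h=\tau_Ht/\chi$.

Let $t_0(z)=z_1$ and $\varrho(x)=\sum_{z\notin H}P(x,z)|z_1|$. By (3.1) and (3.2),
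$$F_Ht_0(x)=t_0(x)/\chi-\varrho(x)+O(\theta L\langle x_1\rangle^{-1-\sigma}).$$
Apply $\tau_H$, and use (5.5), $\tau_H\ge I$ and $t\ge t_0$. This gives
$$h(x)\ge x_1+\varrho(x)-C\theta L\langle x_1\rangle.$$
Since $\varrho(x)\gtrsim L$ for $x_1\le L/2$, we conclude that $h(x)\asymp L\langle x_1\rangle$. So $h$ has the properties stated in Theorem 1(c).

### 5.4 The image formula

Fix $x,y\in H$ with $\lambda=\lambda(x-y)$ smaller than a suitable constant. Put $R=\lambda^{-1/2}$, so that $|x-y|\ge100RL$. Write $\mathsf o$ for any quantity that is $O(\lambda^{1/48})$. In particular, $(\varepsilon+1/R)^{\sigma/2}=\mathsf o$. Let
$$u=B(x-y)\,\Xi(|x-y|,t(x),t(y)).$$

Suppose that $x',y'\in H'$ are within $3RL$ of $x,y$ respectively. By (4.6) and (2.5), moving from $(x,y)$ to $(x',y')$ changes $B$ and $\Xi$ by factors $1+O(R\lambda)$. The same holds if we also add $L$ to both heights in $\Xi$. So (4.8) and (2.4) give
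$$U(x',y')=u\,t(x')t(y')+\mathsf o\,\Gamma(x',y'),\qquad\Gamma(x',y')\asymp uL^2\langle x_1'\rangle\langle y_1'\rangle.\tag{5.12}$$

We now separate the effect of the wall near $x$ from its effect near $y$. Let $\mathcal N=\{w\in H:|w-x|\le2RL\}$. For $y'\in H'$ define
$$Z(y')=\sum_{w\in H\setminus\mathcal N}\tau_H(x,w)(I+VU)(w,y')=U(x,y')-\sum_{w\in\mathcal N}\tau_H(x,w)(I+VU)(w,y').$$
The two expressions agree by (5.2). The function $Z$ has three properties.

1. For all $y'$, $|Z(y')|\lesssim\Gamma(x,y')$. This follows from (5.6) and (5.10).
2. If $|y'-x|\le RL$, then $Z(y')=\mathsf o\,\Gamma(x,y')$. Use the first expression: $w$ is farther than $RL$ from both $x$ and $y'$, so the first tail bound of Lemma 5.2 applies.
3. If $|y'-y|\le RL$, then $Z(y')=u\,h(x)t(y')+\mathsf o\,\Gamma(x,y')$.

To prove the third property, use the second expression, whose sum equals
$$\sum_{w\in\mathcal N,\ z\in H'}\tau_H(x,w)V(w,z)U(z,y').$$
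The terms with $|w-z|>RL$ total $\mathsf o\,\Gamma(x,y')$. In the others, (5.12) and (5.6) allow us to replace $U(z,y')$ by $u\,t(z)t(y')$ at the same cost. By the second tail bound, the result is $u\,(\tau_HVt)(x)\,t(y')+\mathsf o\,\Gamma(x,y')$. Subtracting this from $U(x,y')$ proves the property.

Transposing (5.2) gives $U(I-V^{\mathsf T}\tau_H)=\tau_H$ on $H\times H$. Multiplying on the left by $F_H$ gives $(I+VU)(I-V^{\mathsf T}\tau_H)=I$. Since $y\notin\mathcal N$, we obtain the exact identity
$$\tau_H(x,y)=Z(y)-\sum_{y'\in H',\ w\in H}Z(y')V(w,y')\tau_H(w,y).$$

By property 1 and Lemma 5.2, the terms with $y'$ farther than $RL$ from both $x$ and $y$ total $\mathsf o\,\Gamma(x,y)$. By property 2 and (5.6), so do the terms with $y'$ near $x$. For $y'$ near $y$, use property 3 and complete the sum using the second tail bound. This gives
$$\tau_H(x,y)=u\,h(x)\bigl[t(y)-(\tau_HVt)(y)\bigr]+\mathsf o\,\Gamma(x,y)=(1+\mathsf o)\,u\,h(x)h(y),$$
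where the last step uses (5.12) and the lower bound on $h$.

Finally, replace $t(x),t(y)$ by $h(x),h(y)$ in the definition of $u$. By (2.5) and (5.11), the first replacement changes $\log\Xi$ by at most a constant times
$$\langle x_1\rangle^{1-\sigma}\bigl(\langle x_1\rangle^{-1}\wedge\lambda\bigr)\le\lambda^\sigma,$$
and similarly for the second. With Proposition 4.3, this gives
$$\tau_H(x,y)=(1+\mathsf o)\,\tau(x-y)\,\Theta(|x-y|,h(x)h(y)).$$

This proves (c), and with (2.4) the second half of (a), when $\lambda$ is small. If $\lambda$ is not small, then $|x-y|\lesssim L$, because $\varepsilon$ is small. In that range $\tau_H\asymp\tau\asymp\theta$ by Lemma 4.4, and $\Theta(|x-y|,h(x)h(y))\asymp1$. So both statements hold there too.

## 6. The critical point

Theorem 1 is now proved for $\beta<\beta_c$, with constants independent of $\beta$. Fix $L$ and let $\beta\uparrow\beta_c$. Connection events are increasing unions of increasing local events, so $\tau$ and $\tau_H$ converge to their critical values. Also $\kappa\to0$, $\varphi\to0$ and $Y_\kappa\to Y_0$.

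Choose a sequence along which $b$ and every $h(k)$ converge. All the statements pass to the limit, which completes the proof of Theorem 1. Corollary 2 follows from (b), (c) and $Y_0(r)=Y_0(1)r^{2-d}$. ∎
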